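\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{definition}
\newtheorem{nthm}{Theorem}[section]
\newtheorem{nlemma}[nthm]{Lemma}
\newtheorem{nprop}[nthm]{Proposition}
\newtheorem{ncon}[nthm]{Conjecture}
\newtheorem{defi}[nthm]{Definition}
\newtheorem{eg}[nthm]{Example}
\newtheorem{remark}[nthm]{Remark}
\newtheorem{assumptions}[nthm]{Assumptions}

\newcommand{\CC}{\mathbb{C}}\newcommand{\QQ}{\mathbb{Q}}\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\FF}{\mathbb{F}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cM}{\mathcal{M}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cP}{\mathcal{P}}\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cU}{\mathcal{U}}\newcommand{\cV}{\mathcal{V}}
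\newcommand{\fB}{\mathfrak{B}}
\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\rk}{rk}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Non-contractible Calabi-Yau stability manifolds from null-homologous objects}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that a connected component of the space of Bridgeland stability conditions on a simply connected projective Calabi-Yau threefold need not be contractible, or even aspherical. The examples are the fibre product of two general rational elliptic surfaces, and a small resolution of the quintic with $125$ nodes. The topology comes from null-homologous objects supported on flopping curves. To detect it, we extend stability conditions from any projective nodal threefold to a projective small resolution, and prove that the extensions have the support property on the full numerical Grothendieck group. Using the extensions of Hodge structures attached to null-homologous objects, we also show that the group of derived autoequivalences of a very general quintic threefold is not finitely generated.
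\end{abstract}

\tableofcontents

\section{Introduction}
Mirror symmetry identifies the K\"ahler moduli space of a Calabi-Yau threefold $X$ with the complex moduli space of its mirror. Kontsevich proposed that loops in this space act on $D^b(X)$ by autoequivalences. Building on work of Douglas, Bridgeland \cite{Br07} introduced stability conditions, with the aim of recovering the K\"ahler moduli space from $D^b(X)$ itself.

We work over $\CC$. A Calabi-Yau threefold is smooth, projective and simply connected, with trivial canonical bundle. We write $\Lambda$ for the numerical Grothendieck group of $X$ and fix a norm on $\Lambda_\RR$.

\begin{defi}[{\cite{Br07}}]
A \emph{slicing} $\cP$ of $D^b(X)$ is a family of full additive subcategories $\cP(\phi)$, $\phi\in\RR$, such that $\cP(\phi+1)=\cP(\phi)[1]$, $\Hom(\cP(\phi),\cP(\phi'))=0$ for $\phi>\phi'$, and every object has a finite Harder-Narasimhan (HN) filtration with factors in $\cP(\phi_1),\dots,\cP(\phi_r)$, $\phi_1>\dots>\phi_r$. A \emph{stability condition} is a slicing together with a homomorphism $Z:\Lambda\to\CC$ such that, for some $c>0$ and all $0\neq E\in\cP(\phi)$,
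\[
Z(E)\in\RR_{>0}\,e^{i\pi\phi}\qquad\text{and}\qquad \|E\|\leq c\,|Z(E)|.
\]
The inequality is the \emph{support property}. A stability condition is \emph{geometric} if all skyscraper sheaves are stable of the same phase.
\end{defi}

Stability conditions form a complex manifold $\Stab(X)$ of dimension $\rk\Lambda$, on which $\Aut D^b(X)$ acts. For K3 surfaces, Bridgeland \cite{Br08} conjectured that a distinguished component is the universal cover of a period domain, which would describe $\Aut D^b(X)$ in terms of the fundamental group of a moduli space. He also raised the question of contractibility in general \cite[Remark~3.4]{Br09}. This has become a folklore conjecture, see \cite{QW,Smi,Rek}. In the setting for which stability conditions were designed, it reads:

\begin{ncon}\label{con}
For a Calabi-Yau threefold $X$, every connected component of $\Stab(X)$ is contractible.
\end{ncon}

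\begin{eg}
The analogous statement holds for curves of positive genus \cite{Mac}, for the distinguished component of a K3 surface of Picard rank one \cite{BB}, and for components of finite type in the sense of Qiu-Woolf \cite{QW}. The geometric locus of any surface is contractible \cite{Rek}.
\end{eg}

For a long time even the non-emptiness of $\Stab(X)$ was known for only a few Calabi-Yau threefolds. Li \cite{Li} has now proved it for all smooth projective varieties, and Li-Liu-Liu-Macr\`i-Perry-Stellari-Zhao \cite{LLL} treat singular projective schemes. Nordskova \cite{Nor} and Ouchi-Yoshida \cite{OY} show that the stability manifold of a quintic can have infinitely many components. This leaves open the topology of each component. Chen-Huang-Qiu-Yu \cite{CHQY1} find non-contractible stability spaces for categories attached to differentials on genus one curves. We know of no earlier counterexample to Conjecture \ref{con}.

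Theorem \ref{thm: quintic} below uses an idea of Hugtenburg \cite{Hug}. To a functor he associates the cone of the induced map on cyclic chains. For the inclusion of an object with vanishing Chern character, the cone is an extension of variations of Hodge structures. A null-homologous object thus has a secondary invariant, a normal function, which in the Fukaya category records open Gromov-Witten invariants. For that theorem, we apply this idea to the null-homologous objects that can be built from the sheaves $\cO_C(-1)$, for $C\subset X$ a rigid rational curve. Such objects also appear in the proof of our main result:

\begin{nthm}\label{thm: main}
Let $X$ be one of the following Calabi-Yau threefolds:
\begin{enumerate}
\item a general complete intersection of divisors of degrees $(1,3,0)$ and $(1,0,3)$ in $\PP^1\times\PP^2\times\PP^2$;
\item a projective small resolution of the quintic $\sum_i x_i^5=5\prod_i x_i$ in $\PP^4$.
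\end{enumerate}
Then $\Stab(X)$ has a connected component $\cM$, containing geometric stability conditions, such that $H^*(\cM;\FF_2)$ is infinite-dimensional and $\pi_j(\cM)$ is not finitely generated for some $j\geq2$. In particular, Conjecture \ref{con} is false.
\end{nthm}

Both threefolds have a contraction $f:X\to Y$ of many curves $C_a$ to nodes. Let $\cN\subset D^b(X)$ be generated by the objects $S_a=\cO_{C_a}(-1)$. We treat $D^b(Y)$ as the cone of $\cN\to D^b(X)$, and construct stability conditions on $X$ as extensions of one on $Y$ by one on $\cN$. The central charge on $\cN$ has to vanish on null-homologous objects, and these equations cut out a space $\fB$ with a large amount of topology. The main technical result is:

\begin{nthm}[Theorem \ref{thm: conifold map}]\label{thm: intro conifold}
Let $X$ be a smooth projective threefold, and let $f:X\to Y$ contract disjoint $(-1,-1)$-curves $C_1,\dots,C_k$ as in Assumptions \ref{assumptions}. There are an open subset $\fB^\circ\subset\fB$, weakly homotopy equivalent to $\fB$, and a continuous map
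\[
\sigma:\fB^\circ\to\Stab(X)
\]
which is equivariant for the spherical twists in the $S_a$. Its image contains geometric stability conditions.
\end{nthm}

If the classes of the curves are pairwise non-proportional, then $\fB$ is connected. The twists then give a free action of $\ZZ^k$ on a single component $\cM$. In our examples $k$ exceeds the real dimension of $\cM$, which is impossible if $\cM$ is contractible.

\begin{remark}
Several ingredients have precedents. Smith \cite{Smi} points out that contractibility bounds the cohomological dimension of the stabiliser of a component, and \cite{CHQY2} uses group homology to disprove asphericity for strata of differentials. Toda \cite{Tod} and Hirano-Wemyss \cite{HW} describe stability conditions on the category of objects supported on flopping curves. Our gluing generalises Bridgeland's perverse coherent sheaves \cite{Br02}. Stability conditions with massless objects, and their deformations, are studied by Broomhead-Pauksztello-Ploog-Woolf \cite{BPPW}. Chou \cite{Cho1,Cho2} relates stability conditions on singular surfaces to weak ones on their resolutions. Cheng \cite{Che} shows that a mass-Hom bound implies the full support property. The step specific to our situation is Proposition \ref{prop: support}, which bounds the class of an object on $X$ by the mass of its image on $Y$.
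\end{remark}

\begin{remark}
The proof does not determine $j$, and does not decide whether $\cM$ is simply connected. We do not identify $\cM$ with the distinguished component of \cite{LLL}.
\end{remark}

A smooth quintic has no small contractions, but it has infinitely many rigid rational curves. Here we use the normal functions of null-homologous objects. Bridgeland \cite[Problem~2.8]{Br06} asks for the autoequivalence group of a Calabi-Yau variety. The next theorem shows that, for the quintic, the answer cannot be the fundamental group of any moduli space of finite type.

\begin{nthm}\label{thm: quintic}
For a very general quintic threefold $X$, the group $\Aut D^b(X)$ is not finitely generated.
\end{nthm}

The geometric input is a theorem of Clemens \cite{Cle}. The closest earlier results are those of \cite{Nor} on the same variety, and those of Keating-Smith \cite{KS} on infinite generation for the non-compact conifold. Neither of our main theorems depends on the conditional statements in \cite{Hug}.

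\subsection{Outline}
Section \ref{sec: null} introduces the two constructions attached to null-homologous objects: an extension of $\Lambda_\QQ$, and the space $\fB$. Section \ref{sec: setup} collects the results we quote. In Section \ref{sec: slicing} we lift a slicing from $Y$ to $X$ and prove the support estimate. In Section \ref{sec: map} we deform it to a stability condition. Section \ref{sec: applications} contains the proofs of Theorems \ref{thm: main} and \ref{thm: quintic}.

\section{Null-homologous objects}\label{sec: null}
Let $X$ be a smooth projective threefold. Homological and numerical equivalence agree on $X$, so the Chern character embeds $\Lambda_\QQ$ in $H^*(X;\QQ)$. We call the elements of $K_{hom}:=\ker(K(X)_\QQ\to\Lambda_\QQ)$ \emph{null-homologous}.

\subsection{The relative Grothendieck group}
In this subsection $X$ is Calabi-Yau, and $J$ is its intermediate Jacobian. For $E\in K_{hom}$, represent $\ch_2(E)\in CH^2(X)_\QQ$ by a cycle $z$. The classes in $H_3(X,|z|;\QQ)$ bounding a multiple of $z$ give an extension of mixed Hodge structures
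\[
0\to H^3(X;\QQ(2))\to V_E\to\QQ\to0.
\]
This is the counterpart for coherent sheaves of the extension in \cite{Hug}. By \cite{Car}, its class $\nu(E)\in J\otimes\QQ$ is the Abel-Jacobi invariant of $\ch_2(E)$.

\begin{defi}
The \emph{relative Grothendieck group} is $\Lambda^{rel}:=K(X)_\QQ/\ker\nu$. With $J_0:=\nu(K_{hom})$, it fits into an exact sequence
\begin{equation}\label{eq: extension}
0\to J_0\to\Lambda^{rel}\to\Lambda_\QQ\to0.
\end{equation}
\end{defi}

\begin{nlemma}\label{lem: equivariant}
The group $\Aut D^b(X)$ acts on the sequence \eqref{eq: extension}. Every finite-dimensional subspace of $J_0$ is contained in an invariant finite-dimensional subspace of $J_0$.
\end{nlemma}
\begin{proof}
An autoequivalence $\Phi$ has a Fourier-Mukai kernel \cite{Orl}. By Grothendieck-Riemann-Roch there are $\gamma_i\in CH^i(X\times X)_\QQ$ with $\ch(\Phi E)=\sum_i\gamma_{i*}\ch(E)$. In particular $\Phi$ preserves $K_{hom}$. For $E\in K_{hom}$ we have $\ch_0(E)=\ch_1(E)=0$ in the rational Chow ring, since $\mathrm{Pic}^0(X)=0$. Hence
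\[
\ch_2(\Phi E)=\gamma_{3*}\ch_2(E)+\gamma_{2*}\ch_3(E).
\]
Abel-Jacobi maps commute with correspondences, and the Albanese variety of $X$ is trivial. So $\nu(\Phi E)=[\gamma_3]_*\nu(E)$, which proves the first claim. The operator $[\gamma_3]_*$ belongs to the finite-dimensional $\QQ$-algebra $\mathcal{E}$ of Hodge endomorphisms of $H^3(X;\QQ)$. If $J_1\subset J_0$ is finite-dimensional, then $\mathcal{E}J_1\cap J_0$ is the required subspace.
\end{proof}

\begin{nprop}\label{prop: locally finite}
If $G\subset\Aut D^b(X)$ is a finitely generated subgroup, then every $G$-orbit in $\Lambda^{rel}$ spans a finite-dimensional subspace.
\end{nprop}
\begin{proof}
Let $\Phi_1,\dots,\Phi_r$ generate $G$ as a monoid. Choose a finite-dimensional subspace $V\subset\Lambda^{rel}$ which contains the given vector and surjects onto $\Lambda_\QQ$. There is a finite-dimensional $J_1\subset J_0$ with $\Phi_iV\subset V+J_1$ for all $i$. By Lemma \ref{lem: equivariant} we may take $J_1$ invariant. Then $V+J_1$ is $G$-invariant.
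\end{proof}

\subsection{Charges vanishing on null-homologous objects}
Let $S_1,\dots,S_k\in D^b(X)$ have non-zero classes in $\Lambda$.

\begin{defi}
Set
\[
\fB:=\big\{(W,\psi)\in\Hom(\Lambda,\CC)\times\RR^k\;\big|\;W(S_a)\in\RR_{>0}\,e^{i\pi\psi_a}\text{ for all }a\big\}.
\]
\end{defi}

\begin{remark}
The cone of the map $\ZZ^k\to\Lambda$, $e_a\mapsto[S_a]$, has odd homology $R=\{r\mid\sum_a r_a[S_a]=0\}$. Putting $\ell_a=\log|W(S_a)|+i\pi\psi_a$ makes $\fB$ an affine bundle over
\[
\Big\{\ell\in\CC^k\;\Big|\;\sum_a r_ae^{\ell_a}=0\text{ for all }r\in R\Big\}.
\]
If no combination of the $S_a$ is null-homologous, then $R=0$ and $\fB$ is contractible.
\end{remark}

\begin{nlemma}\label{lem: B}
If any two of the classes $[S_a]$ are linearly independent, then $\fB$ is connected. If moreover any three are linearly independent, then $\fB$ is simply connected.
\end{nlemma}
\begin{proof}
Let $\Omega\subset\Hom(\Lambda,\CC)$ be the complement of the hyperplanes $W(S_a)=0$. The projection $\fB\to\Omega$ is the $\ZZ^k$-cover defined by the winding numbers of the functions $W(S_a)$. When the hyperplanes are distinct, these winding numbers give an isomorphism $H_1(\Omega;\ZZ)\cong\ZZ^k$. Thus $\fB$ is the universal abelian cover of $\Omega$.

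Under the second hypothesis, a generic plane in $\PP(\Hom(\Lambda,\CC))$ meets the hyperplanes in a line arrangement with only double points. The complement of such an arrangement has abelian fundamental group, and by Zariski's hyperplane theorem this group is $\pi_1(\Omega/\CC^*)$; see \cite[Chapter~5]{OT}. As $\Omega\cong\CC^*\times(\Omega/\CC^*)$, the group $\pi_1(\Omega)$ is abelian.
\end{proof}

\section{Technical setup}\label{sec: setup}
\subsection{Slicings}
We write $\phi^\pm_\cP(E)$ for the largest and smallest HN phases of $E$, and $\cP(I)$ for the objects with all HN phases in $I$. The distance $d(\cP,\cQ)$ is the supremum of $|\phi^\pm_\cP(E)-\phi^\pm_\cQ(E)|$ over $E\neq0$. We use four standard facts.
\begin{enumerate}
\item[(S1)] If $\cQ(\phi)\subset\cP([\phi-\eta,\phi+\eta])$ for all $\phi$, then $d(\cP,\cQ)\leq\eta$ \cite[Lemma~6.1]{Br07}.
\item[(S2)] Two stability conditions with the same central charge, whose slicings are at distance less than $1$, are equal \cite[Lemma~6.4]{Br07}.
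\item[(S3)] The map $\Stab(X)\to\Hom(\Lambda,\CC)$ is a local homeomorphism \cite{Br07,Bay}.
\item[(S4)] Let $\cB$ be the heart of a bounded t-structure, and let $Z$ send its non-zero objects to $\RR_{>0}\,e^{i\pi(0,1]}$. Suppose that for each $E\in\cB$, the subobjects $A$ with $\Re Z(A)\leq\max(0,\Re Z(E))$ have finitely many classes in $\Lambda$. Then the shifts of the $Z$-semistable objects of $\cB$ form a slicing \cite[Section~3]{Bay}, \cite[Proposition~5.3]{Br07}.
\end{enumerate}

\subsection{Conifold contractions}
\begin{assumptions}\label{assumptions}
$X$ is a smooth projective threefold and $Y$ is a normal projective variety. The morphism $f:X\to Y$ contracts disjoint smooth rational curves $C_1,\dots,C_k$, each with normal bundle $\cO(-1)^{\oplus2}$, and is an isomorphism elsewhere.
\end{assumptions}

These are in force until the end of Section \ref{sec: criterion}. All functors are derived. Put $S_a:=\cO_{C_a}(-1)$. These objects are mutually orthogonal and spherical: $\Ext^*(S_a,S_a)$ is $\CC$ in degrees $0$ and $3$ and vanishes otherwise, and
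\begin{equation}\label{eq: serre}
\Hom(S_a[n],E)\cong\Hom(E,S_a[n+3])^*.
\end{equation}
The spherical twists $T_aE=\mathrm{Cone}(R\Hom(S_a,E)\otimes S_a\to E)$ are commuting autoequivalences \cite{ST}. They satisfy
\begin{equation}\label{eq: twists}
T_aS_a\cong S_a[-2],\qquad T_aS_b\cong S_b\quad(b\neq a),\qquad f_*T_aE\cong f_*E.
\end{equation}

The singularities of $Y$ are nodes, so $f_*f^*\cong\mathrm{id}$ on $D^-(Y)$. A coherent sheaf killed by $f_*$ is an iterated extension of the $S_a$ \cite[Section~3.5]{VdB}, hence a direct sum of them. The fibres of $f$ have dimension at most one, so for $E\in D^-(X)$ there are exact sequences
\[
0\to R^1f_*\cH^{i-1}(E)\to\cH^i(f_*E)\to R^0f_*\cH^i(E)\to0.
\]
Thus $f_*E=0$ if and only if every $\cH^i(E)$ is a direct sum of sheaves $S_a$. If $f_*E$ is merely bounded, then $\cH^i(E)$ has this form for $i\ll0$.

For $G\in D^b(X)$, define $N_G\in D^-(X)$ by the triangle
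\begin{equation}\label{eq: cone}
f^*f_*G\to G\to N_G.
\end{equation}
Then $f_*N_G=0$, so $N_G$ is a direct sum of complexes $N_{G,a}$ supported on the curves $C_a$. Since $f_*S_a=0$, adjunction gives
\begin{equation}\label{eq: cone homs}
\Hom(N_G,S_a[n])\cong\Hom(G,S_a[n]).
\end{equation}

\subsection{Stability conditions on the nodal threefold}
We need the following extension of \cite{Li}. Property (2) is the mass-Hom bound of Halpern-Leistner and Robotis \cite{HLR}, applied to semistable objects.

\begin{nthm}[{\cite{LLL}; for (2) see Theorem 1.3 there}]\label{thm: LLL}
Let $Y$ be a projective variety, possibly singular. There is a stability condition $(Z_Y,\cP_Y)$ on $D^b(Y)$, with the support property for a lattice of finite rank, such that:
\begin{enumerate}
\item $Z_Y$ is numerical, that is, a linear combination of functions $\chi(P,-)$ with $P$ perfect;
\item for each perfect complex $P$ there is $c_P$ with $\dim\Hom(P,F)\leq c_P|Z_Y(F)|$ for all semistable $F$;
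\item skyscraper sheaves are stable of phase $1$.
\end{enumerate}
\end{nthm}

Fix such a stability condition. By (1), the function $Z_0(E):=Z_Y(f_*E)$ factors through $\Lambda$. Property (3) is used only in Lemma \ref{lem: geometric}. We need (2) for complexes which are not perfect, one degree at a time:

\begin{nlemma}\label{lem: nonperfect}
For $M\in D^b(Y)$ and $j\in\ZZ$ there is a constant $c$ such that $\dim\Ext^j(M,F)\leq c\,|Z_Y(F)|$ for all semistable $F$ with phase in $(0,1]$.
\end{nlemma}
\begin{proof}
Embed $Y\subset\PP^r$ and put $P=\bigoplus_{p=0}^r\cO_Y(p)$. Then $\Ext^i(P,F)=0$ when $i+1<\phi^-(P)$. By Beilinson's resolution, the pushforward of $F$ to $\PP^r$ is an iterated extension of the objects $R\Gamma(F(-p))\otimes\Omega_{\PP^r}^p(p)[p]$, $0\leq p\leq r$. So there is one $n_0$ with $F\in D^{\geq-n_0}(Y)$ for all such $F$. A sufficiently long brutal truncation $M'$ of a locally free resolution of $M$ then satisfies $\Ext^j(M,F)\cong\Ext^j(M',F)$ for all such $F$. Apply (2) to $M'[-j]$.
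\end{proof}

\section{The relative slicing}\label{sec: slicing}
\subsection{Construction}
Fix $\psi\in\RR^k$. We construct a slicing of $D^b(X)$ which lies over $\cP_Y$ and gives $S_a$ the phase $\psi_a$.

\begin{defi}
For $I=(\phi,\infty)$ or $I=[\phi,\infty)$, define extension-closed subcategories of $D^b(X)$ by
\begin{align*}
\cU_I&:=\{A\mid f_*A\in\cP_Y(I),\ \Hom(A,S_a[n])=0\text{ whenever }\psi_a+n\notin I\},\\
\cV_I&:=\{B\mid f_*B\in\cP_Y(\RR\setminus I),\ \Hom(S_a[n],B)=0\text{ whenever }\psi_a+n\in I\}.
\end{align*}
The \emph{relative slicing} is $\cP_\psi(\phi):=\cU_{[\phi,\infty)}\cap\cV_{(\phi,\infty)}$.
\end{defi}

Note that $\cU_I[1]\subset\cU_I$ and $\cV_I[-1]\subset\cV_I$. Also $S_a[n]\in\cU_I$ whenever $\psi_a+n\in I$.

\begin{nlemma}\label{lem: modification}
Suppose $\Hom(S_a[m],B)=0$ for $m>n$. Let $B'$ be the cone of the evaluation map $\Hom(S_a[n],B)\otimes S_a[n]\to B$. Then $\Hom(S_a[m],B')=0$ for $m\geq n$. Dually, suppose $\Hom(B,S_a[m])=0$ for $m<n$. Then the fibre $B''$ of $B\to\Hom(B,S_a[n])^*\otimes S_a[n]$ satisfies $\Hom(B'',S_a[m])=0$ for $m\leq n$.
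\end{nlemma}
\begin{proof}
Evaluation induces an isomorphism on $\Hom(S_a[n],-)$. Now use the long exact sequence, and the vanishing of $\Ext^p(S_a,S_a)$ for $p<0$ and $p=1$. The second statement is dual.
\end{proof}

Neither operation changes $f_*B$, or the morphisms to and from shifts of $S_b$ for $b\neq a$.

\begin{nlemma}\label{lem: t-structure}
We have $\Hom(\cU_I,\cV_I)=0$. Every $E\in D^b(X)$ lies in a triangle $A\to E\to B$ with $A\in\cU_I$ and $B\in\cV_I$.
\end{nlemma}
\begin{proof}
Let $A\in\cU_I$ and $B\in\cV_I$. We have $\Hom(f^*f_*A,B)=\Hom(f_*A,f_*B)=0$, so it suffices to show $\Hom(N_A,B)=0$. If the top cohomology sheaf of $N_{A,a}$ is in degree $-n$, there is a non-zero map $N_A\to S_a[n]$. By \eqref{eq: cone homs}, this forces $\psi_a+n\in I$. Hence each truncation $\tau_{\geq-m}N_A$ is an iterated extension of objects $S_a[n']$ with $\psi_a+n'\in I$, and has no non-zero map to $B$. As $B$ is bounded, the same holds for $N_A$.

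Given $E$, take the triangle $A_Y\to f_*E\to B_Y$ with $A_Y\in\cP_Y(I)$ and $B_Y\in\cP_Y(\RR\setminus I)$. Put $A_0=\tau_{\geq-m}f^*A_Y$. For $m\gg0$ the following hold:
\begin{itemize}
\item the adjoint map $f^*A_Y\to E$ factors through $A_0$;
\item $f_*\tau_{<-m}f^*A_Y=0$, so that $f_*A_0\cong A_Y$;
\item $\Hom(A_0,S_a[n])=\Hom(f^*A_Y,S_a[n])=0$ for all $n\leq m$, so that $A_0\in\cU_I$.
\end{itemize}
The cone $B_0$ of $A_0\to E$ has $f_*B_0\cong B_Y$. For each $a$ in turn, apply Lemma \ref{lem: modification} to the largest $n$ for which $S_a[n]$ maps non-trivially to $B_0$, and repeat as long as $\psi_a+n\in I$. The integer $n$ drops at each step. After finitely many steps we reach $B\in\cV_I$. By the octahedral axiom, the fibre of $E\to B$ is an iterated extension of $A_0$ and objects $S_a[n]\in\cU_I$.
\end{proof}

\begin{nprop}\label{prop: slicing}
$\cP_\psi$ is a slicing, with $\cP_\psi(I)=\cU_I$ and $\cP_\psi(\RR\setminus I)=\cV_I$. Moreover,
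\[
d(\cP_\psi,\cP_{\psi'})\leq\max_a|\psi_a-\psi'_a|\qquad\text{and}\qquad T_a\cP_\psi=\cP_{\psi+2e_a}.
\]
\end{nprop}
\begin{proof}
The shift axiom is clear, and the Hom-vanishing follows from Lemma \ref{lem: t-structure}. For $E\neq0$, let $t(E)$ be the largest among the HN phases of $f_*E$ and the numbers $\psi_a+n$ with $\Hom(S_a[n],E)\neq0$. This finite set is non-empty: if $f_*E=0$, the lowest cohomology sheaf of $E$ gives a non-zero map $S_a[n]\to E$. We have $E\in\cV_I$ exactly when $t(E)\notin I$.

Take the triangle $A\to E\to B$ for $I=[t(E),\infty)$. Both $B[-1]$ and $E$ lie in $\cV_{(t(E),\infty)}$, so $A\in\cP_\psi(t(E))$. If $B\neq0$, then $t(B)<t(E)$, and we repeat with $B$. The values of $t$ that occur lie in the locally finite set consisting of the HN phases of $f_*E$ and the cosets $\psi_a+\ZZ$. Choose $\phi_0$ with $E\in\cU_{(\phi_0,\infty)}$. Non-zero objects of this category have $t>\phi_0$. The object $B$ lies in it again, as an extension of $E$ and $A[1]$. So the process stops, and gives an HN filtration.

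The inclusions $\cP_\psi(I)\subset\cU_I$ and $\cP_\psi(\RR\setminus I)\subset\cV_I$ are equalities by orthogonality. The two formulae now follow from the definition of $\cU_I$ and $\cV_I$, using (S1) and \eqref{eq: twists}.
\end{proof}

\subsection{Pure objects}
The pair $(Z_0,\cP_\psi)$ is not a stability condition, because $Z_0(S_a)=0$. We separate the $S_a$ from the other semistable objects.

\begin{defi}
An object $E\in\cP_\psi(\phi)$ is \emph{$\psi$-pure} if $\Hom(S_a[n],E)=\Hom(E,S_a[n])=0$ whenever $\psi_a+n=\phi$.
\end{defi}

\begin{nlemma}\label{lem: pure}
Every object of $\cP_\psi(\phi)$ is an iterated extension of one pure object of phase $\phi$ and objects $S_a[n]$ with $\psi_a+n=\phi$. A non-zero pure object $E$ has $f_*E\neq0$.
\end{nlemma}
\begin{proof}
For each pair $(a,n)$ with $\psi_a+n=\phi$, apply the first operation of Lemma \ref{lem: modification} and then the second. The first is an extension by copies of $S_a[n+1]$, so it creates no maps to $S_a[m]$ with $m<n$. The second is an extension by copies of $S_a[n-1]$, so it creates no maps from $S_a[m]$ with $m\geq n$. The result is therefore pure.

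Suppose $E\neq0$ is pure and $f_*E=0$. The extreme cohomology sheaves of a summand supported on one curve give non-zero maps $S_a[n]\to E$ and $E\to S_a[m]$ with $n\geq m$. Purity requires $\psi_a+n<\phi<\psi_a+m$, a contradiction.
\end{proof}

\subsection{The support estimate}
We first compute the cone \eqref{eq: cone} for a line bundle. For $G,E\in D^b(X)$ there is a convergent spectral sequence
\begin{equation}\label{eq: ss}
E_2^{p,n}=\Ext^p(\cH^{-n}(N_{G,a}),E)\;\Rightarrow\;\Ext^{p+n}(N_{G,a},E),
\end{equation}
in which $d_r$ has bidegree $(r,1-r)$.

\begin{nlemma}\label{lem: periodic}
Let $L$ be an ample line bundle on $X$, and let $l_a=L\cdot C_a$. Then $\cH^{-n}(N_{L,a})\cong S_a^{\oplus l_a}$ for odd $n\geq1$, and it vanishes for all other $n$.
\end{nlemma}
\begin{proof}
Write $\cH^{-n}(N_{L,a})=S_a^{\oplus\mu_n}$, so that $\mu_n=0$ for $n\ll0$. Take $E=S_a$ in \eqref{eq: ss}. The only differentials are
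\[
d_3:\CC^{\mu_n}=E_3^{0,n}\to E_3^{3,n-2}=\CC^{\mu_{n-2}}.
\]
By \eqref{eq: cone homs}, the abutment is $H^*(\PP^1,\cO(-1-l_a))$, which is $\CC^{l_a}$ in degree $1$. So $d_3$ is injective for $n\neq1$ and surjective for $n\neq0$. Injectivity gives $\mu_n=0$ for even $n$ and for $n<1$. The abutment then gives $\mu_1=l_a$, and bijectivity gives $\mu_n=\mu_{n-2}$ for $n\geq2$.
\end{proof}

\begin{nprop}\label{prop: support}
For every $b>0$ there is a constant $c_b$ such that
\[
\|E\|\leq c_b\,|Z_0(E)|
\]
for all $\psi\in[-b,b]^k$ and all $\psi$-pure objects $E$.
\end{nprop}
\begin{proof}
After a shift, $E$ has phase $\phi\in(0,1]$. Put $F=f_*E\in\cP_Y(\phi)$. We call a quantity \emph{controlled} if it is at most $|Z_Y(F)|$ times a constant independent of $E$ and $\psi$.

By purity and \eqref{eq: serre}, $\Ext^p(S_a,E)$ vanishes unless
\begin{equation}\label{eq: three degrees}
\psi_a-\phi<p<\psi_a-\phi+3.
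\end{equation}
This allows at most three consecutive values of $p$, all with $|p|\leq b+3$.

Let $G\in D^b(X)$. By Proposition \ref{prop: slicing}, the HN phases of $E$ for the fixed slicing $\cP_0$ lie in $[-b,1+b]$. Compare these with the $\cP_0$-phases of $G$ and of $G\otimes\omega_X[3]$, and use Serre duality. We obtain $j_G$, independent of $E$ and $\psi$, with $\Ext^j(G,E)=0$ for $|j|\geq j_G$. The triangle \eqref{eq: cone} gives an exact sequence
\begin{equation}\label{eq: les}
\Ext^{j-1}(f_*G,F)\to\Ext^j(N_G,E)\to\Ext^j(G,E)\to\Ext^j(f_*G,F).
\end{equation}
For each fixed $j$, the dimensions of the outer terms are controlled, by Lemma \ref{lem: nonperfect}.

First take $G=L$ ample. By Lemma \ref{lem: periodic}, the spectral sequence \eqref{eq: ss} is concentrated in odd $n$, so $d_2=0$. By \eqref{eq: three degrees}, $d_r=0$ for $r\geq3$. Therefore
\[
\dim\Ext^j(N_L,E)=\sum_a\ \sum_{n\geq1\text{ odd}}l_a\dim\Ext^{j-n}(S_a,E).
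\]
Fix two consecutive integers $j$, both larger than $j_L$ and $b+4$. For these, the left side is controlled by \eqref{eq: les}. Every non-zero group $\Ext^p(S_a,E)$ appears on the right side for one of the two. Hence $\sum_{a,p}\dim\Ext^p(S_a,E)$ is controlled.

Now let $G$ be arbitrary, and $|j|<j_G$. Only the finitely many sheaves $\cH^{-n}(N_G)$ with $|j-n|\leq b+3$ contribute to $\Ext^j(N_G,E)$ in \eqref{eq: ss}. Each is a fixed sum of sheaves $S_a$. So $\dim\Ext^j(N_G,E)$ is controlled, and by \eqref{eq: les} so is $\dim\Ext^j(G,E)$. Thus $|\chi(G,E)|$ is controlled. Finitely many functionals $\chi(G,-)$ span the dual of $\Lambda_\RR$, and the result follows.
\end{proof}

\section{The conifold map}\label{sec: map}
\subsection{A deformation lemma}
We need a version of Bridgeland's deformation theorem which starts from a slicing without a compatible central charge; compare \cite[Section~7]{Br07} and \cite{BPPW}. We include a proof. We say that $z\in\CC^*$ \emph{has phase in} $I$ if $z\in\RR_{>0}\,e^{i\pi I}$.

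\begin{nlemma}\label{lem: deformation}
Let $\cP$ be a slicing of $D^b(X)$, let $Z\in\Hom(\Lambda,\CC)$, and let $0<\delta\leq\frac1{100}$ and $c>0$. Suppose that for every non-zero $E\in\cP(\phi)$, the number $Z(E)$ is non-zero with phase in $[\phi-\delta,\phi+\delta]$, and $\|E\|\leq c|Z(E)|$. Then there is a unique $(Z,\cQ)\in\Stab(X)$ with $d(\cP,\cQ)<\frac12$. It satisfies $d(\cP,\cQ)\leq5\delta$.
\end{nlemma}
\begin{proof}
Uniqueness follows from (S2). For vectors in a fixed sector of angle less than $\pi$, the sum of the lengths is at most a constant times the length of the sum. Hence there is $c'$ such that
\begin{equation}\label{eq: sector}
\|E\|\leq c'|Z(E)|\quad\text{for }E\in\cP(I),\ I\text{ an interval of length at most }\tfrac34.
\end{equation}
If such an $E$ is non-zero, then $Z(E)\neq0$ and has phase within $\delta$ of $I$.

\emph{Step 1: the heart.} Let $\cA=\cP((-\frac12,\frac12])$. Let $\cT\subset\cA$ consist of the objects whose non-zero quotients all have $\Im Z>0$. Let $\cF\subset\cA$ consist of those whose subobjects all have $\Im Z\leq0$. Both are closed under extensions, $\Hom(\cT,\cF)=0$, and
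\[
\cP((\delta,\tfrac12])\subset\cT\subset\cP([-\delta,\tfrac12]),\qquad
\cP((-\tfrac12,-\delta))\subset\cF\subset\cP((-\tfrac12,\delta]).
\]
To see that $(\cT,\cF)$ is a torsion pair, it is thus enough to decompose $E\in\cP([-\delta,\delta])$. A subobject $A\subset E$ lies in $\cP((-\frac12,\delta])$, and $E/A$ lies in $\cP([-\delta,\frac12])$. If $\Im Z(A)\geq0$, then $Z(A)$ and $Z(E/A)$ are zero or have phase in $[-2\delta,\frac12+\delta]$. Their sum is fixed, so by \eqref{eq: sector} such subobjects have finitely many classes.

Choose $A$ with $\Im Z(A)$ maximal and, among these, with $\Re Z(A)$ minimal. By maximality, $E/A\in\cF$, and every quotient of $A$ has $\Im Z\geq0$. In particular every quotient $Q$ of $A$ lies in $\cP([-\delta,\frac12])$. If $Q\neq0$ and $\Im Z(Q)=0$, then $Z(Q)>0$, and the kernel of $A\to Q$ contradicts minimality. So $A\in\cT$.

Let $\cB=\langle\cF[1],\cT\rangle\subset\cP([-\delta,1+\delta])$ be the tilted heart. We have $\Im Z\geq0$ on $\cB$. A non-zero object with $\Im Z=0$ lies in $\cF[1]$, so it has $Z<0$.

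\emph{Step 2: HN filtrations.} Fix $E\in\cB$. Let $A\subset E$ satisfy $\Re Z(A)\leq\max(0,\Re Z(E))$, and write $H^i$ for cohomology with respect to $\cA$. The map $H^{-1}(A)\to H^{-1}(E)$ is injective, and its cokernel embeds in $H^{-1}(E/A)$. So $H^{-1}(A)$ and the cokernel both lie in $\cF$, and $H^{-1}(A)$ has finitely many possible classes. It follows that $Z(H^0(A))$ has real part bounded above. Its imaginary part lies in $[0,\Im Z(E)]$, and it is zero or has phase in $[0,\frac12+\delta]$. Hence it is bounded, and $H^0(A)$ has finitely many possible classes too. By (S4) we obtain a slicing $\cQ$.

\emph{Step 3: the distance.} For $E\in\cB$ and $\beta\in[\delta,1-\delta)$, consider the $\cP$-truncation $E_{>\beta}\to E\to E_{\leq\beta}$. This is a short exact sequence in $\cB$, because $\cP((\delta,1-\delta))\subset\cB$, $\cF$ is closed under subobjects, and $\cT$ is closed under quotients. Let $E\in\cQ(\phi)$ with $\phi\in(0,1]$.

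If $\phi<1-2\delta$, take $\beta=\max(\phi,3\delta)+\delta$. A non-zero $E_{>\beta}$ would have central charge of phase in $(\beta-\delta,1+2\delta]$, and would destabilise $E$. So $\phi_\cP^+(E)\leq\phi+4\delta$. For $\phi\geq1-2\delta$ this bound holds because $\phi^+_\cP(E)\leq1+\delta$.

If $\phi>3\delta$, take $\beta=\min(\phi,1-3\delta)-2\delta$. A non-zero $E_{\leq\beta}$ would have central charge of phase in $[-2\delta,\beta+\delta]$, and would destabilise $E$. So $\phi^-_\cP(E)\geq\phi-5\delta$. For $\phi\leq3\delta$ this bound holds because $\phi^-_\cP(E)\geq-\delta$.

Thus $\cQ(\phi)\subset\cP([\phi-5\delta,\phi+5\delta])$. The distance bound follows from (S1), and the support property from \eqref{eq: sector}.
\end{proof}

\subsection{Construction}
Let $\fB$ be the space of Section \ref{sec: null} for the objects $S_a$, and set $\delta=\frac1{100}$.

\begin{defi}
Let $\fB^\circ$ be the interior of the set of $(W,\psi)\in\fB$ such that
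\[
|W(E)|\leq\sin(\pi\delta)\,|Z_0(E)|\quad\text{for all $\psi$-pure objects }E.
\]
\end{defi}

\begin{nlemma}\label{lem: weak equivalence}
The inclusion $\fB^\circ\subset\fB$ is a weak homotopy equivalence.
\end{nlemma}
\begin{proof}
The homeomorphisms $(W,\psi)\mapsto(tW,\psi)$ of $\fB$, for $0<t\leq1$, send $\fB^\circ$ into itself. By Proposition \ref{prop: support}, they send any given compact subset of $\fB$ into $\fB^\circ$ once $t$ is small.
\end{proof}

\begin{nlemma}\label{lem: hypothesis}
For $(W,\psi)\in\fB^\circ$, the slicing $\cP_\psi$ and the charge $Z=Z_0+W$ satisfy the hypotheses of Lemma \ref{lem: deformation}.
\end{nlemma}
\begin{proof}
Let $E\neq0$ be pure of phase $\phi$. By Lemma \ref{lem: pure}, $Z_0(E)\in\RR_{>0}\,e^{i\pi\phi}$. So $Z(E)$ has phase within $\delta$ of $\phi$, and $|Z(E)|\geq\frac12|Z_0(E)|$. Proposition \ref{prop: support} then bounds $\|E\|$. For $S_a[n]$, the number $Z(S_a[n])=W(S_a[n])$ has phase exactly $\psi_a+n$, and there are only finitely many such classes. By Lemma \ref{lem: pure}, the class of any non-zero object of $\cP_\psi(\phi)$ is a non-empty sum of classes of these two kinds. Their charges lie in a sector of angle $2\pi\delta$, so both conditions pass to the sum.
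\end{proof}

\begin{defi}
The \emph{conifold map} $\sigma:\fB^\circ\to\Stab(X)$ sends $(W,\psi)$ to the stability condition with central charge $Z_0+W$ whose slicing is within $5\delta$ of $\cP_\psi$.
\end{defi}

\begin{nlemma}
The conifold map is continuous.
\end{nlemma}
\begin{proof}
By (S3), there is a continuous local section $W'\mapsto\tau(W')$ through $\sigma(W,\psi)$, where $\tau(W')$ has central charge $Z_0+W'$. By Proposition \ref{prop: slicing}, the slicings of $\sigma(W,\psi)$ and $\sigma(W',\psi')$ are at distance at most $10\delta+\max_a|\psi_a-\psi'_a|$. So (S2) gives $\sigma(W',\psi')=\tau(W')$ for $(W',\psi')$ near $(W,\psi)$.
\end{proof}

\subsection{The conifold map respects twists}
Let $\Gamma=\ZZ^k$ act on $\Stab(X)$ through the twists, so that $e_a\cdot(Z,\cQ)=(Z\circ T_a^{-1},T_a\cQ)$. The twists fix the classes $[S_b]$, so $\Gamma$ also acts on $\fB$, by
\[
e_a\cdot(W,\psi)=(W\circ T_a^{-1},\psi+2e_a).
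\]

\begin{nlemma}
The subset $\fB^\circ$ is $\Gamma$-invariant, and $\sigma$ is $\Gamma$-equivariant.
\end{nlemma}
\begin{proof}
By \eqref{eq: twists}, we have $Z_0\circ T_a^{-1}=Z_0$, and $T_a$ identifies the $\psi$-pure objects with the $(\psi+2e_a)$-pure objects. This gives the invariance. Equivariance follows from $T_a\cP_\psi=\cP_{\psi+2e_a}$ and the uniqueness in Lemma \ref{lem: deformation}.
\end{proof}

\begin{nlemma}\label{lem: geometric}
Let $L$ be ample, let $\psi=(\frac12,\dots,\frac12)$, and let $W(E)=i\,c_1(L)\cdot\ch_2(E)$. Then $\sigma(tW,\psi)$ is geometric for small $t>0$.
\end{nlemma}
\begin{proof}
For $x\in X$, the definitions give $\cO_x\in\cP_\psi(1)$. As $t\to0$, the proof of Lemma \ref{lem: hypothesis} applies with arbitrarily small $\delta$. So the distance $\eta$ from $\cP_\psi$ to the slicing of $\sigma(tW,\psi)$ tends to $0$.

Suppose $\cO_x$ is not stable. Its filtration by stable factors gives a triangle $A\to\cO_x\to B$, with $A$ and $B$ non-zero objects of $\cP_\psi([1-2\eta,1+2\eta])$. No $S_a[n]$ has its phase in this interval. By Lemma \ref{lem: pure}, $f_*A$ and $f_*B$ are non-zero objects of $\cP_Y([1-2\eta,1+2\eta])$. Their HN factors have $|Z_Y|\leq2|Z_0(\cO_x)|$. By the support property on $Y$, semistable objects with this bound have only finitely many central charges. So for $\eta$ small, independently of $x$, all these factors have phase exactly $1$. This contradicts the stability of $\cO_{f(x)}$.

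Finally, the sheaves $\cO_x$ have the same class and have phases near $1$, so their phases agree.
\end{proof}

Together, these lemmas prove:

\begin{nthm}\label{thm: conifold map}
The conifold map $\sigma:\fB^\circ\to\Stab(X)$ is continuous and $\Gamma$-equivariant, and its image contains geometric stability conditions. Its domain is weakly homotopy equivalent to $\fB$.
\end{nthm}

\section{Stability manifolds and autoequivalences of Calabi-Yau threefolds}\label{sec: applications}
\subsection{A non-contractibility criterion}\label{sec: criterion}

\begin{nlemma}\label{lem: dimension}
Let $\ZZ^k$ act on a non-empty connected manifold $M$ of dimension less than $k$. Suppose there is a continuous map $M\to\RR^k$ which is equivariant for the translation action. Then $H^*(M;\FF_2)$ is infinite-dimensional.
\end{nlemma}
\begin{proof}
The equivariant map shows that the action is free and proper. Suppose $H^*(M;\FF_2)$ is finite-dimensional, with top non-zero degree $q$. Then a finite-index subgroup $\Gamma'\cong\ZZ^k$ acts trivially on it. In the Cartan-Leray spectral sequence of $M\to M/\Gamma'$, the corner term $H^k(\Gamma';H^q(M;\FF_2))$ is non-zero and survives. Thus $H^{k+q}(M/\Gamma';\FF_2)\neq0$. But $M/\Gamma'$ is a manifold of dimension less than $k$.
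\end{proof}

\begin{nthm}\label{thm: criterion}
Let $f:X\to Y$ satisfy Assumptions \ref{assumptions}. Suppose that $k>2\rk\Lambda$, and that the numerical classes of the $C_a$ are pairwise linearly independent. Then $\Stab(X)$ has a component $\cM$, containing geometric stability conditions, with $H^*(\cM;\FF_2)$ infinite-dimensional. If any three of the classes are linearly independent, then $\pi_j(\cM)$ is not finitely generated for some $2\leq j\leq2\rk\Lambda$.
\end{nthm}
\begin{proof}
We have $\ch_2(S_a)=[C_a]$. By Lemmas \ref{lem: B} and \ref{lem: weak equivalence}, $\fB^\circ$ is connected. So its image lies in one component $\cM$, of real dimension $2\rk\Lambda$. By Theorem \ref{thm: conifold map}, $\cM$ is $\Gamma$-invariant and contains geometric stability conditions. The map
\[
\cM\to\RR^k,\qquad(Z,\cQ)\mapsto\big(\tfrac12\phi^+_\cQ(S_a)\big)_a
\]
is continuous, and is equivariant by \eqref{eq: twists}. Lemma \ref{lem: dimension} gives the first claim.

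Under the second hypothesis, $\fB^\circ$ is simply connected. So $\sigma$ lifts to a map $\widetilde\sigma$ into the universal cover $\widetilde\cM$. Each $\gamma\in\Gamma$ has a unique lift $\widetilde\gamma$ to $\widetilde\cM$ with $\widetilde\gamma\circ\widetilde\sigma=\widetilde\sigma\circ\gamma$. By uniqueness, these lifts form an action of $\Gamma$. Lemma \ref{lem: dimension} now applies to $\widetilde\cM$, so $H_i(\widetilde\cM;\ZZ)$ is not finitely generated for some $i\leq2\rk\Lambda$. By Serre's Hurewicz theorem modulo finitely generated groups, the same is true of $\pi_j(\widetilde\cM)=\pi_j(\cM)$ for some $2\leq j\leq i$.
\end{proof}

\subsection{The examples}
For a threefold we have $\rk\Lambda\leq2+2b_2(X)$. It is therefore enough to contract more than $4+4b_2(X)$ curves, any three of which are independent.

\begin{eg}\label{eg: fibre product}
Let $g_0,g_1,h_0,h_1$ be general ternary cubics, and let
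\[
X=\{x_0g_0(y)+x_1g_1(y)=0,\ \ x_0h_0(z)+x_1h_1(z)=0\}\subset\PP^1\times\PP^2\times\PP^2.
\]
This is the fibre product over $\PP^1$ of two rational elliptic surfaces. They are the blow-ups of $\PP^2$ in the base points $p_1,\dots,p_9$ and $q_1,\dots,q_9$ of the two pencils. By Schoen \cite{Sch88}, $X$ is a Calabi-Yau threefold with $b_2(X)=19$.

Projection to $\PP^2\times\PP^2$ maps $X$ onto $Y=\{g_0h_1=g_1h_0\}$. It is an isomorphism away from the $81$ points $(p_i,q_j)$. At these points the four cubics are local coordinates on $\PP^2\times\PP^2$. So $Y$ has a node there, and $X$ is its standard small resolution. Thus Assumptions \ref{assumptions} hold for the curves $C_{ij}=\PP^1\times\{p_i\}\times\{q_j\}$.

Let $D_l$ and $D'_m$ be the pullbacks to $X$ of the exceptional curves over $p_l$ and $q_m$. Then $D_l\cdot C_{ij}=-\delta_{li}$ and $D'_m\cdot C_{ij}=-\delta_{mj}$. Up to sign, this is the incidence matrix of the complete bipartite graph $K_{9,9}$. Any three edges of a bipartite graph form a forest, so their incidence vectors are linearly independent. Finally, $k=81>80=4+4b_2(X)$.
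\end{eg}

\begin{eg}\label{eg: quintic}
Let $Y=\{\sum x_i^5=5\prod x_i\}\subset\PP^4$. By Schoen \cite{Sch86}, its singularities are $125$ nodes, and it has projective small resolutions $X$, which are Calabi-Yau with $b_2(X)=25$. The group
\[
G=\Big\{\zeta\in\mu_5^5\ \Big|\ \prod\zeta_i=1\Big\}\big/\mu_5
\]
acts simply transitively on the nodes, so we index the exceptional curves by $g\in G$. The space $V=\mathrm{Cl}(Y)_\QQ/\mathrm{Pic}(Y)_\QQ$ has dimension $24$. It embeds in the sum of the analytic local class groups of the nodes, tensored with $\QQ$, which is the regular representation of $G$. Hence $V_\CC$ is the sum of a set $\Sigma$ of $24$ distinct characters. This set is invariant under permutations of the coordinates and under Galois conjugation.

The character group is $\{v\in\FF_5^5\mid\sum v_i=0\}/\langle(1,1,1,1,1)\rangle$. Under these symmetries, its orbits are those of $0$, $(0,1,2,3,4)$, $(1,-1,0,0,0)$ and $(1,1,-1,-1,0)$. Their sizes are $1$, $24$, $40$ and $60$. So $\Sigma$ is the second orbit. It consists of the non-zero vectors on six lines, namely the points of the smooth conic $\sum v_i^2=0$ in $\PP^2(\FF_5)$.

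Up to sign, intersection with $C_g$ is the functional on $V_\CC$ with coordinates $(\chi(g))_{\chi\in\Sigma}$. An element $g\neq1$ is annihilated by at most two of the six lines, so $\sum_{\chi\in\Sigma}\chi(g)\in\{-6,-1,4\}$. The Hermitian Gram matrix of any three of the functionals therefore has diagonal entries $24$, and off-diagonal entries of modulus at most $6$. Such a matrix is invertible. Finally, $k=125>104=4+4b_2(X)$.
\end{eg}

Applying Theorem \ref{thm: criterion} to Examples \ref{eg: fibre product} and \ref{eg: quintic} proves Theorem \ref{thm: main}.

\subsection{Autoequivalences of the quintic}
We return to the extension \eqref{eq: extension}. Clemens proves:

\begin{nthm}[{\cite{Cle}}]\label{thm: clemens}
A very general quintic threefold contains smooth rational curves $C_1,C_2,\dots$ with normal bundle $\cO(-1)^{\oplus2}$, of degrees $d_1,d_2,\dots$, such that the Abel-Jacobi invariants of the cycles $d_1C_n-d_nC_1$ span an infinite-dimensional subspace of $J\otimes\QQ$.
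\end{nthm}

Let $X$ be such a quintic, and let $T_n$ be the twist in the spherical object $S_n=\cO_{C_n}(-1)$.

\begin{nprop}
No finitely generated subgroup of $\Aut D^b(X)$ contains all the $T_n$.
\end{nprop}
\begin{proof}
We have $\chi(S_n,\cO_X(1))=d_n$, so
\[
T_n[\cO_X(1)]=[\cO_X(1)]-d_n[S_n]\in\Lambda^{rel}.
\]
If a finitely generated group contained all the $T_n$, Proposition \ref{prop: locally finite} would show that the classes $[S_n]$ span a finite-dimensional subspace of $\Lambda^{rel}$. Since $b_4(X)=1$ and $\chi(S_n)=0$, the objects
\[
E_n=S_n^{\oplus d_1}\oplus S_1^{\oplus d_n}[1]
\]
are null-homologous. The class of $E_n$ in $\Lambda^{rel}$ is $\nu(E_n)$, the Abel-Jacobi invariant of $d_1C_n-d_nC_1$. This contradicts Theorem \ref{thm: clemens}.
\end{proof}

This proves Theorem \ref{thm: quintic}.

\end{document}
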